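\documentclass[10pt,a4paper]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\DeclareMathOperator{\range}{range}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\Col}{Col}
\newcommand{\image}{\mathbin{''}}
\newcommand{\GCH}{\mathrm{GCH}}
\newcommand{\A}{\mathbb{A}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\begin{document}
\title{Indestructible measurability and partial strong compactness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that if the measurability of $\kappa$ is indestructible under $\kappa$-directed closed forcing, then in a generic extension $\kappa$ is $\kappa^{+n}$-strongly compact for every $n<\omega$. Level by level, this places the preservation of measurability and of weak compactness under collapses between partial strong compactness and its normal counterparts, supercompactness and $\Pi^1_1$-subcompactness.
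\end{abstract}
\maketitle

\section{Introduction}
Strongly compact cardinals go back to the work of Keisler and Tarski on infinitary logic \cite{KeislerTarski}, and supercompact cardinals arise from them by adding normality (see \cite{Kanamori}). One of the main applications of normality is Laver's theorem \cite{Laver}, that a supercompact cardinal $\kappa$ can be made indestructible under $\kappa$-directed closed forcing. In particular, a measurable cardinal $\kappa$ can remain measurable when $\kappa^+$, or any larger cardinal, is collapsed to $\kappa$.

This modest looking consequence of Laver's theorem is expected to be very strong, but its consistency strength is unknown. Apter and Hamkins \cite{ApterHamkins} proved that if even the weak compactness of $\kappa$ is made indestructible by a preparation that resembles Laver's, then $\kappa$ was supercompact in the ground model. When nothing is assumed about the origin of the model, the lower bounds of which we are aware come from inner model theory and do not reach a superstrong cardinal. For instance, Jensen, Schimmerling, Schindler and Steel \cite{StackingMice} obtained an inner model with proper classes of Woodin cardinals and of strong cardinals from a cardinal $\kappa$ which is weakly compact after the collapse of $\kappa^+$.

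In this paper we obtain lower bounds of another kind, by forcing. Our main result is that an indestructibly measurable cardinal $\kappa$ becomes $\kappa^{+n}$-strongly compact, for all $n<\omega$ simultaneously, in a generic extension. The first step is simple to state: if $\kappa$ is measurable, and is still measurable after $2^\kappa$ is collapsed to $\kappa$, then adding one Cohen subset to $\kappa^+$ makes it $\kappa^+$-strongly compact. If only the weak compactness of $\kappa$ survives this collapse, we obtain $\mathcal{L}_{\kappa,\kappa}$-compactness for languages of size $2^\kappa$.

Hayut and Magidor \cite{HayutMagidor} studied two parallel hierarchies: the partial forms of strong compactness, and the partial forms of supercompactness and $\Pi^1_1$-subcompactness, which are obtained from them by imposing normality. Our results show that at each finite level, indestructibility under collapses lies between the two in consistency strength. So if the hierarchies are equiconsistent level by level, then the strength of these indestructibility statements is determined exactly. We do not construct new inner models. We also fall short of a fully strongly compact cardinal: the method stops at $\kappa^{+\omega}$, for a reason which is explained in Lemma \ref{lemma: barrier}.

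The collapse adds an ultrafilter which measures the sets of the ground model. We turn it into a real ultrafilter using a generic filter for an \emph{ultrapower} of the collapse. The point is that such a filter can be added without collapsing cardinals, and that each new ultrafilter can be used to form the ultrapower for the next step. Composing an embedding with an ultrapower in order to find a missing generic filter is an idea of Magidor (see \cite{ApterCummings}), and a similar passage from generic ultrafilters to real ones occurs in the constructions of non-regular ultrafilters from dense ideals (see \cite{Huberich,Foreman}). For a measure on $\kappa$, generic filters over the ultrapower are constructed from a diamond sequence by Benhamou and Goldberg \cite{BenhamouGoldberg}; see Remark \ref{remark: diamond}.

In Section \ref{section: preliminaries} we collect some facts about partial strong compactness and collapses. Section \ref{section: ultrapowers} deals with ultrapowers of the collapse, and Section \ref{section: climbing} contains the main theorems. In Section \ref{section: subcompactness} we supply the matching upper bounds.

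\section{Partial strong compactness and collapses}\label{section: preliminaries}
The material in this section is known. Throughout the paper $\kappa$ is an inaccessible cardinal. We follow \cite{Cummings} for the terminology of forcing. We take $\Col(\kappa,\theta)$ to be the tree ${}^{<\kappa}\theta$, ordered by reverse inclusion. Note that this poset and the set $P_\kappa\theta$ are not changed by $\kappa$-closed forcing.

\begin{definition}
The cardinal $\kappa$ is \emph{indestructibly measurable} if it is measurable in every generic extension by a $\kappa$-directed closed forcing, including the trivial one.
\end{definition}

It will be convenient to treat the partial forms of strong compactness together.

\begin{definition}
Let $\theta\geq\kappa$, and for $\alpha<\theta$ let $\hat\alpha=\{x\in P_\kappa\theta\mid \alpha\in x\}$. A \emph{field} on $P_\kappa\theta$ is a family $\mathcal{F}$ of subsets of $P_\kappa\theta$ which contains every $\hat\alpha$ and is closed under complements and under intersections of size $<\kappa$. A \emph{fine measure} on $\mathcal{F}$ is a set $\mathcal{U}\subseteq\mathcal{F}$ such that:
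\begin{enumerate}
\item $\hat\alpha\in\mathcal{U}$ for every $\alpha<\theta$.
\item For every $Y\in\mathcal{F}$, either $Y$ or its complement belongs to $\mathcal{U}$.
\item Any family of fewer than $\kappa$ members of $\mathcal{U}$ has a non-empty intersection.
\end{enumerate}
\end{definition}
Thus, $\kappa$ is \emph{$\theta$-strongly compact} if the field of all subsets of $P_\kappa\theta$ carries a fine measure, and it is $\kappa$-strongly compact if and only if it is measurable. As in \cite{HayutMagidor}, \emph{$\mathcal{L}_{\kappa,\kappa}$-compactness for languages of size $\theta$} is the statement that an $\mathcal{L}_{\kappa,\kappa}$-theory in such a language has a model whenever all its subsets of size $<\kappa$ do. For $\theta=2^\kappa$, it implies that every $\kappa$-complete filter on $\kappa$ extends to a $\kappa$-complete ultrafilter, see \cite{Hayut}.

\begin{lemma}\label{lemma: fields}
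Let $\theta=\theta^{<\kappa}$. If every field on $P_\kappa\theta$ of size $\theta$ carries a fine measure, then $\mathcal{L}_{\kappa,\kappa}$-compactness for languages of size $\theta$ holds.
\end{lemma}
\begin{proof}
Let $T=\{\varphi_\alpha\mid\alpha<\theta\}$ be a theory whose subsets of size $<\kappa$ have models. Close the language under Skolem functions of arities $<\kappa$. Since $\theta^{<\kappa}=\theta$, there are at most $\theta$ sentences in the new language. For $x\in P_\kappa\theta$, pick a model $M_x$ of $\{\varphi_\alpha\mid\alpha\in x\}$ which interprets the Skolem functions correctly. For a sentence $\varphi$, let $Y_\varphi=\{x\mid M_x\models\varphi\}$, and let $\mathcal{U}$ be a fine measure on a field of size $\theta$ which contains all these sets.

Let us identify closed terms $s,t$ when $Y_{s=t}\in\mathcal{U}$. The proof of \L{}o\'s's theorem shows that the resulting term model satisfies $\varphi$ if and only if $Y_\varphi\in\mathcal{U}$. As $\hat\alpha\subseteq Y_{\varphi_\alpha}$, it is a model of $T$.
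\end{proof}

The next lemma is our only source of measures.
\begin{lemma}\label{lemma: generic measures}
Let $\mathcal{F}$ be a field on $P_\kappa\theta$ and let $g\colon\kappa\to\theta$ be generic for $\Col(\kappa,\theta)$. Assume either that $\kappa$ is measurable in $V[g]$, or that $\kappa$ is weakly compact in $V[g]$ and $|\mathcal{F}|^V\leq\theta$. Then $\mathcal{F}$ carries a fine measure in $V[g]$.
\end{lemma}
\begin{proof}
For $Y\in\mathcal{F}$, let $Y^*=\{\gamma<\kappa\mid g\image\gamma\in Y\}$. In $V[g]$ there is a $\kappa$-complete filter $U$ on $\kappa$ which contains the co-bounded sets and measures every $Y^*$. This is clear in the first case. In the second case there are only $\kappa$ sets to measure, so it follows from the filter property of weakly compact cardinals. Since $g$ is onto, $\hat\alpha^*$ is co-bounded for every $\alpha$. Therefore, $\{Y\in\mathcal{F}\mid Y^*\in U\}$ is a fine measure.
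\end{proof}

We will also need the absorption property of the collapse, see \cite[Section 14]{Cummings}.
\begin{lemma}\label{lemma: absorption}
Let $\mu$ be regular, let $\theta=\theta^{<\mu}\geq\mu$ and let $\mathbb{P}$ be a separative $\mu$-closed poset of size at most $\theta$. Then $\mathbb{P}\times\Col(\mu,\theta)$ is forcing equivalent to $\Col(\mu,\theta)$. If $\theta=\mu$ and $\mathbb{P}$ is atomless, then $\mathbb{P}$ is forcing equivalent to $\Add(\mu,1)$.
\end{lemma}

\section{Ultrapowers of the collapse}\label{section: ultrapowers}
In this section $\lambda=\lambda^{<\kappa}$ is a regular cardinal, $\kappa$ is $\lambda$-strongly compact and $\theta\geq\kappa$.

Since $\lambda$ is regular and $|P_\kappa\lambda|=\lambda$, there is an injection $e\colon P_\kappa\lambda\to\lambda$ such that $x\subseteq e(x)$ for all $x$. Let $K$ be the image of a fine measure under $e$. Let $x_\xi=e^{-1}(\xi)$ for $\xi\in\range e$, and $x_\xi=\emptyset$ otherwise. So $K$ is a $\kappa$-complete ultrafilter on $\lambda$, and
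\begin{equation}\label{equation: cover}
x_\xi\subseteq\xi,\qquad |x_\xi|<\kappa,\qquad \{\xi<\lambda\mid\alpha\in x_\xi\}\in K\ \text{ for every }\alpha<\lambda.
\end{equation}
The words ``almost all'' will refer to $K$.

\begin{definition}
Let $\A=\A(K,\theta)$ be the ultrapower $\Col(\kappa,\theta)^\lambda/K$. Its conditions are the classes $[f]$ of functions $f\colon\lambda\to\Col(\kappa,\theta)$, and $[f]\leq[f']$ if $f(\xi)\supseteq f'(\xi)$ for almost all $\xi$.

A filter $H\subseteq\A$ is \emph{rich} if for every dense open set $D\subseteq\Col(\kappa,\theta)$ there is $[h]\in H$ such that $h(\xi)\in D$ for almost all $\xi$.
\end{definition}

If $j\colon V\to M$ is the ultrapower embedding by $K$, then $\A$ is isomorphic to $j(\Col(\kappa,\theta))$. In $M$, this poset is separative, atomless and $j(\kappa)$-directed closed. Since $j(\kappa)>\kappa$ and $M$ is closed under $\kappa$-sequences, $\A$ is separative, atomless and $\kappa^+$-directed closed in $V$.

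The following lemma explains the interest in rich filters.
\begin{lemma}\label{lemma: transfer}
Assume that there is a rich filter $H\subseteq\A$. If $\Col(\kappa,\theta)$ forces that a field $\mathcal{F}\in V$ carries a fine measure, then $\mathcal{F}$ carries a fine measure in $V$.
\end{lemma}
\begin{proof}
Let $\dot{\mathcal{U}}$ be a name for a fine measure on $\mathcal{F}$. Let $\mathcal{U}$ be the set of all $Y\in\mathcal{F}$ for which there is $[h]\in H$ such that
\[\{\xi<\lambda\mid h(\xi)\Vdash \check{Y}\in\dot{\mathcal{U}}\}\in K.\]
Every condition forces $\hat\alpha$ into $\dot{\mathcal{U}}$, so $\hat\alpha\in\mathcal{U}$.

Let $\langle Y_i\mid i<\eta\rangle$ be members of $\mathcal{F}$, where $\eta<\kappa$. By the $\kappa$-closure of the collapse, the set of conditions which decide all the statements ``$\check Y_i\in\dot{\mathcal{U}}$'' is dense and open. Pick $[h]\in H$ such that $h(\xi)$ belongs to this set for almost all $\xi$. Taking $\eta=1$, and using the fact that $K$ is an ultrafilter, we see that every member of $\mathcal{F}$ or its complement is in $\mathcal{U}$.

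Let us assume now that $Y_i\in\mathcal{U}$ for all $i<\eta$, as witnessed by $[h_i]\in H$. For each $i$, the conditions $h(\xi)$ and $h_i(\xi)$ are compatible for almost all $\xi$, and therefore $h(\xi)\Vdash\check Y_i\in\dot{\mathcal{U}}$ for almost all $\xi$. Since $K$ is $\kappa$-complete, there is a single $\xi$ that works for all $i$. Then $h(\xi)$ forces that $\bigcap_{i<\eta}Y_i\neq\emptyset$, so this intersection is indeed non-empty.
\end{proof}

We would like to add a rich filter by forcing with $\A$, and there are two difficulties. First, the model $M$ need not be closed under $\lambda$-sequences, so it is not clear that the forcing preserves $\lambda^+$ or $K$. Second, the filter has to be rich in the generic extension, where $\Col(\kappa,\theta)$ has new dense sets. We will overcome both by a careful choice of representatives, similar to the one in Keisler's proof that regular ultrapowers are universal (see \cite[Section 4.3]{ChangKeisler}).

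\begin{definition}
Let $\gamma\leq\lambda$. A sequence $\langle f_\alpha\mid\alpha<\gamma\rangle$ of functions from $\lambda$ to $\Col(\kappa,\theta)$ is \emph{coherent} if $f_\alpha(\xi)\subseteq f_\beta(\xi)$ whenever $\xi<\lambda$ and $\alpha<\beta$ are both in $x_\xi\cap\gamma$. In this case we define
\[f^*_\gamma(\xi)=\bigcup\{f_\alpha(\xi)\mid\alpha\in x_\xi\cap\gamma\}.\]
\end{definition}
Since $|x_\xi|<\kappa$, each $f^*_\gamma(\xi)$ is a condition in $\Col(\kappa,\theta)$.

\begin{lemma}\label{lemma: coherent}
Let $\langle f_\alpha\mid\alpha<\gamma\rangle$ be coherent.
\begin{enumerate}
\item $[f^*_\gamma]\leq[f_\alpha]$ for all $\alpha<\gamma$. If $\gamma=\beta+1$, then $[f^*_\gamma]=[f_\beta]$.
\item If $\gamma<\lambda$, then every condition $a\leq[f^*_\gamma]$ has a representative $f_\gamma$ such that $\langle f_\alpha\mid\alpha\leq\gamma\rangle$ is coherent.
\end{enumerate}
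\end{lemma}
\begin{proof}
If $\alpha\in x_\xi\cap\gamma$ then $f^*_\gamma(\xi)\supseteq f_\alpha(\xi)$, with equality when $\gamma=\alpha+1$. So the first assertion follows from (\ref{equation: cover}). For the second, change a representative of $a$ on a set outside of $K$, so that it extends $f^*_\gamma(\xi)$ at every $\xi$.
\end{proof}

\begin{lemma}\label{lemma: strategic}
$\A$ is $(\lambda+1)$-strategically closed.
\end{lemma}
\begin{proof}
During the game, player Even keeps a coherent sequence of representatives for the conditions which were played so far. When it is her turn, at stage $\gamma\leq\lambda$, she plays $[f^*_\gamma]$. By Lemma \ref{lemma: coherent}(1) this move is legal, and any move of player Odd at a successor stage $\gamma$ lies below $[f^*_\gamma]$. By Lemma \ref{lemma: coherent}(2), in both cases the coherent sequence can be continued.
\end{proof}

Let $H\subseteq\A$ be generic over $V$. By Lemma \ref{lemma: strategic}, there are no new $\lambda$-sequences of ordinals in $V[H]$. Thus, $K$ is still a $\kappa$-complete ultrafilter there, and $\A(K,\theta)$ is the same poset in $V$ and in $V[H]$.

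\begin{lemma}\label{lemma: rich}
$H$ is a rich filter in $V[H]$.
\end{lemma}
\begin{proof}
Let $\dot D$ be an $\A$-name for a dense open subset of $\Col(\kappa,\theta)$ and let $a\in\A$. We will find $[h]\leq a$ which forces that all the values of $h$ are in $\dot D$.

Let us construct, by recursion on $\xi<\lambda$, a coherent sequence $\langle f_\xi\mid\xi<\lambda\rangle$ and conditions $r_\xi\in\Col(\kappa,\theta)$ such that $[f_0]\leq a$ and
\[r_\xi\supseteq f^*_\xi(\xi),\qquad [f_\xi]\Vdash_{\A}\check r_\xi\in\dot D.\]
At step $\xi$ the function $f^*_\xi$ is already defined. Since $\dot D$ is forced to be dense, there are $r_\xi\supseteq f^*_\xi(\xi)$ and $a_\xi\leq[f^*_\xi]$ such that $a_\xi\Vdash\check r_\xi\in\dot D$. For $\xi=0$, the condition $[f^*_0]$ is trivial and we take $a_0\leq a$. Let $f_\xi$ be a representative of $a_\xi$ as in Lemma \ref{lemma: coherent}(2).

Now let $h(\xi)=r_\xi$, and fix $\alpha<\lambda$. For almost all $\xi$ we have $\alpha\in x_\xi$. For such $\xi$ we have $\alpha<\xi$, since $x_\xi\subseteq\xi$, and therefore
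\[h(\xi)\supseteq f^*_\xi(\xi)\supseteq f_\alpha(\xi).\]
We conclude that $[h]\leq[f_\alpha]$ for every $\alpha<\lambda$. So $[h]\leq a$, and $[h]$ forces that $h(\alpha)=r_\alpha\in\dot D$ for every $\alpha<\lambda$.
\end{proof}

\section{Up to \texorpdfstring{$\kappa^{+\omega}$}{the omega-th successor}}\label{section: climbing}
We are ready to state the main results.

\begin{theorem}\label{theorem: main}
Let $\kappa$ be indestructibly measurable. Then there is a $\kappa^+$-directed closed forcing which forces that $\kappa$ is $\kappa^{+n}$-strongly compact and $2^{\kappa^{+n}}=\kappa^{+n+1}$, for every $n<\omega$.
\end{theorem}

\begin{theorem}\label{theorem: levels}
Let $n<\omega$ and assume that $\GCH$ holds in the interval $[\kappa,\kappa^{+\omega})$. Assume that $\kappa$ is measurable, and that it remains measurable after forcing with $\Col(\kappa,\kappa^{+m})$, for each $1\leq m\leq n$.
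\begin{enumerate}
\item There is a generic extension in which $\kappa$ is $\kappa^{+n}$-strongly compact.
\item If, in addition, $\kappa$ is weakly compact after forcing with $\Col(\kappa,\kappa^{+n+1})$, then there is a generic extension in which $\mathcal{L}_{\kappa,\kappa}$-compactness for languages of size $\kappa^{+n+1}$ holds.
\end{enumerate}
In both cases the forcing is $\kappa^+$-directed closed, and it preserves the cardinals and the continuum function.
\end{theorem}

Both theorems are obtained by repeated applications of the following lemma, which raises the degree of strong compactness by one cardinal.

\begin{lemma}\label{lemma: step}
Let $\lambda=\lambda^{<\kappa}$ be regular, with $2^\lambda=\lambda^+$, and let $\kappa$ be $\lambda$-strongly compact. Let $\A=\A(K,\lambda^+)$ be as in Section \ref{section: ultrapowers} and let $H\subseteq\A$ be generic.
\begin{enumerate}
\item $V[H]$ has the same cardinals and the same continuum function as $V$.
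\item If $\mu=\mu^{<\kappa}\geq\lambda^+$, then every generic extension of $V[H]$ by $\Col(\kappa,\mu)$ is a generic extension of $V$ by $\Col(\kappa,\mu)$.
\item If $\Col(\kappa,\lambda^+)$ forces over $V$ that $\kappa$ is measurable, then $\kappa$ is $\lambda^+$-strongly compact in $V[H]$.
\item If $\Col(\kappa,\lambda^+)$ forces over $V$ that $\kappa$ is weakly compact, then in $V[H]$, $\mathcal{L}_{\kappa,\kappa}$-compactness for languages of size $\lambda^+$ holds.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $|\A|\leq(\lambda^+)^\lambda=\lambda^+$. As $\A$ adds no $\lambda$-sequences, (1) follows.

The poset $\Col(\kappa,\mu)$ is the same in $V$ and in $V[H]$, so an extension as in (2) is an extension of $V$ by $\A\times\Col(\kappa,\mu)$. Thus, (2) follows from Lemma \ref{lemma: absorption}.

For (3) and (4), let us work in $V[H]$. By (2), the assumption on $\Col(\kappa,\lambda^+)$ is still true in this model. In case (3), let $\mathcal{F}$ be the field of all subsets of $P_\kappa\lambda^+$, as computed in $V[H]$. In case (4), let $\mathcal{F}\in V[H]$ be an arbitrary field on $P_\kappa\lambda^+$ of size $\lambda^+$. By Lemma \ref{lemma: generic measures}, $\Col(\kappa,\lambda^+)$ forces that $\mathcal{F}$ carries a fine measure. By Lemma \ref{lemma: rich} there is a rich filter, so by Lemma \ref{lemma: transfer}, $\mathcal{F}$ carries a fine measure in $V[H]$. This is (3), and (4) follows using Lemma \ref{lemma: fields}.
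\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: levels}]
Note that $(\kappa^{+m})^{<\kappa}=\kappa^{+m}$ for all $m<\omega$. We define generic extensions $V=V_0\subseteq V_1\subseteq\dots\subseteq V_n$, with the same cardinals and continuum function, such that in $V_m$:
\begin{itemize}
\item $\kappa$ is $\kappa^{+m}$-strongly compact, and
\item for $m<k\leq n$, $\Col(\kappa,\kappa^{+k})$ forces that $\kappa$ is measurable.
\end{itemize}
For $m=0$ this is our assumption. Given $V_m$, where $m<n$, let $V_{m+1}$ be its extension by the forcing $\A_m$ which is provided by Lemma \ref{lemma: step} for $\lambda=\kappa^{+m}$. The first requirement holds by clause (3) of the lemma, and the second by clause (2). This proves (1).

If $\Col(\kappa,\kappa^{+n+1})$ forces that $\kappa$ is weakly compact, then by clause (2) of the lemma this remains true in each $V_m$. So (2) is obtained by applying clause (4) in $V_n$, with $\lambda=\kappa^{+n}$.
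\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: main}]
First, we force with the full support iteration of length $\omega$ which at step $n$ adds a Cohen subset to the current $\kappa^{+n+1}$. This forcing is $\kappa^+$-directed closed, so $\kappa$ is indestructibly measurable in the extension $V_0$. Moreover, $\GCH$ holds in $V_0$ in the interval $[\kappa,\kappa^{+\omega})$.

Thus, the assumptions of Theorem \ref{theorem: levels} hold in $V_0$ for all $n$, and the recursion in its proof can be continued for $\omega$ steps. Let $W$ be an extension of $V_0$ by the full support iteration of the forcings $\A_m$, $m<\omega$, and let $V_n$ be the model which is obtained after $n$ steps. The iteration is $\kappa^+$-directed closed, since each of its steps is.

Fix $n<\omega$. By Lemma \ref{lemma: strategic}, every $\A_m$ with $m\geq n$ is $(\kappa^{+n}+1)$-strategically closed. Playing coordinatewise, we see that the same is true for the tail of the iteration, so $W$ and $V_n$ have the same $\kappa^{+n}$-sequences of ordinals. In particular, they agree about the cardinals up to $\kappa^{+n+1}$ and about the subsets of $P_\kappa\kappa^{+n}$. Therefore, the fine measure on $P_\kappa\kappa^{+n}$ from $V_n$ is a fine measure on all subsets of $P_\kappa\kappa^{+n}$ in $W$, and $2^{\kappa^{+n}}=\kappa^{+n+1}$ there.
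\end{proof}

In the model $W$, every set of rank $<\kappa+\omega$ has size less than $\kappa^{+\omega}$. So we obtain a fully strongly compact cardinal, at the price of Replacement.
\begin{corollary}
If $\kappa$ is indestructibly measurable, then in some generic extension $V_{\kappa+\omega}$ is a model of Zermelo set theory with choice in which $P_\kappa X$ carries a fine $\kappa$-complete ultrafilter for every set $X$.
\end{corollary}

At the first level there is no need for an assumption on cardinal arithmetic.
\begin{corollary}\label{corollary: first level}
Let $\kappa$ be measurable.
\begin{enumerate}
\item If $\Col(\kappa,2^\kappa)$ forces that $\kappa$ is measurable, then $\Add(\kappa^+,1)$ forces that $\kappa$ is $\kappa^+$-strongly compact.
\item If $\Col(\kappa,2^\kappa)$ forces that $\kappa$ is weakly compact, then $\Add(\kappa^+,1)$ forces $\mathcal{L}_{\kappa,\kappa}$-compactness for languages of size $2^\kappa$.
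\end{enumerate}
\end{corollary}
\begin{proof}
An extension by $\Add(\kappa^+,1)$ has the form $V[c_0][c_1]$, where $c_0$ and $c_1$ are mutually generic for this forcing. In $V[c_0]$, $\kappa$ is measurable, $2^\kappa=\kappa^+$, and $\Col(\kappa,\kappa^+)$ is isomorphic to $\Col(\kappa,2^\kappa)^V$. By Lemma \ref{lemma: absorption}, an extension of $V[c_0]$ by this poset is an extension of $V$ by $\Col(\kappa,2^\kappa)$. So Lemma \ref{lemma: step} applies in $V[c_0]$, with $\lambda=\kappa$. The forcing $\A$ which it provides is separative, atomless, $\kappa^+$-closed and of size $\kappa^+$. Therefore it is equivalent to $\Add(\kappa^+,1)$, and $V[c_0][c_1]$ is an extension of $V[c_0]$ by $\A$.
\end{proof}

\begin{remark}\label{remark: diamond}
Assume $\diamondsuit(S^{\kappa^+}_\kappa)$ and let $j\colon V\to M$ be the ultrapower by a measure on $\kappa$. By \cite{BenhamouGoldberg}, for every poset which is $\kappa^+$-closed and of size at most $j(\kappa^+)$ in $M$, there is an $M$-generic filter in $V$. An $M$-generic filter for $j(\Col(\kappa,\kappa^+))$ is rich. So, by Lemmas \ref{lemma: generic measures} and \ref{lemma: transfer}, in this case the conclusions of Corollary \ref{corollary: first level} hold already in $V$.
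\end{remark}

The measures that we obtain cannot be expected to be normal. Indeed, the least measurable cardinal can be indestructible \cite{ApterGitik}. It remains the least measurable cardinal in our extension, so it is not $2^\kappa$-supercompact there.

Let us show that rich filters cannot raise the degree of strong compactness by more than one cardinal at a time. The definition of a rich filter makes sense for an ultrafilter on any set.
\begin{lemma}\label{lemma: barrier}
Let $K$ be a $\kappa$-complete ultrafilter on a set $I$, and assume that there is a rich filter $H$ on $\Col(\kappa,\theta)^I/K$. Then $\kappa$ is $\mu$-strongly compact for every cardinal $\mu\in[\kappa,\theta)$.
\end{lemma}
\begin{proof}
For $\alpha<\theta$, pick $[h_\alpha]\in H$ such that $\alpha\in\range h_\alpha(i)$ for almost all $i$. Let $X_\beta=\{\alpha<\theta\mid[h_\beta]\leq[h_\alpha]\}$. Compatible conditions are comparable, so the sets $X_\beta$ form a chain under inclusion, whose union is $\theta$. The union of a chain of sets of size $<\mu$ has size at most $\mu$, and hence $|X_\beta|\geq\mu$ for some $\beta$. The image of $K$ under the map $i\mapsto X_\beta\cap\range h_\beta(i)$ is a fine $\kappa$-complete ultrafilter on $P_\kappa X_\beta$.
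\end{proof}
The forcing $\Col(\kappa,\kappa^{+\omega})$ collapses $\kappa^{+\omega+1}$ as well. So the next step after Theorem \ref{theorem: main} would require a rich filter for $\theta=\kappa^{+\omega+1}$, and such a filter can exist only if $\kappa$ is already $\kappa^{+\omega}$-strongly compact.

\section{Back to subcompactness}\label{section: subcompactness}
In this section we verify that the assumptions of Theorem \ref{theorem: levels} can be forced from the normal versions of its conclusions. The argument is the usual one for indestructibility \cite{Laver,Hamkins}, and we include it in order to keep track of the levels. We use the following characterization of the $\Pi^1_1$-subcompact cardinals of Neeman and Steel \cite{NeemanSteel}, which is proved in \cite[Section 2]{HayutMagidor}.

\begin{lemma}\label{lemma: subcompact}
Let $\theta>\kappa$ be regular. Then $\kappa$ is $\theta$-$\Pi^1_1$-subcompact if and only if every transitive model $M$ with $|M|=|H(\theta)|$ and ${}^{<\kappa}M\subseteq M$ admits an elementary embedding $j\colon M\to N$ with critical point $\kappa$, such that $N$ is transitive, ${}^{<\kappa}N\subseteq N$, $j(\kappa)>\theta$ and $j\image M\in N$.
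\end{lemma}

\begin{lemma}\label{lemma: upper bound}
Let $n<\omega$ and assume that $\GCH$ holds in $[\kappa,\kappa^{+\omega})$. There is a forcing $\mathbb{P}$ of size $\kappa$ such that, if $G\subseteq\mathbb{P}$ is generic:
\begin{enumerate}
\item If $\kappa$ is $\kappa^{+n}$-supercompact in $V$, then it is measurable in $V[G]$, and in every extension of $V[G]$ by $\Col(\kappa,\kappa^{+m})$, $1\leq m\leq n$.
\item If $\kappa$ is $\kappa^{+n+1}$-$\Pi^1_1$-subcompact in $V$, then in addition it is weakly compact in every extension of $V[G]$ by $\Col(\kappa,\kappa^{+n+1})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathbb{Q}_0(\gamma)$ be the trivial forcing, and let $\mathbb{Q}_m(\gamma)=\Col(\gamma,\gamma^{+m})$ for $m\geq1$. Let $\mathbb{P}$ be the Easton support iteration which at each inaccessible $\gamma<\kappa$ forces with the lottery sum of the posets $\mathbb{Q}_m(\gamma)$, $m\leq n+1$. It has size $\kappa$, and under either assumption it is $\kappa$-c.c.

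Let $m\leq n$, let $g$ be generic for $\mathbb{Q}=\mathbb{Q}_m(\kappa)$ over $V[G]$, and let $j\colon V\to N$ be the ultrapower by a normal measure on $P_\kappa\kappa^{+m}$. Below the condition which chooses $\mathbb{Q}$ at stage $\kappa$, we have
\[j(\mathbb{P}\ast\dot{\mathbb{Q}})\cong\mathbb{P}\ast\dot{\mathbb{Q}}\ast\dot{\mathbb{R}}.\]
In $V[G][g]$, the model $N[G][g]$ is closed under $\kappa$-sequences, and $\mathbb{R}$ is $\kappa^+$-closed. The number of dense subsets of $\mathbb{R}$ in $N[G][g]$ is at most $|j(\kappa^{+m+1})|^V=(\kappa^{+m+1})^V$, which is $\kappa^+$ in $V[G][g]$. If $m\geq 1$, then the function $j\circ g$ belongs to $N[G][g]$, and it is a master condition for $j(\mathbb{Q})$. So in $V[G][g]$ we can construct an $N[G][g]$-generic filter for $\mathbb{R}$ below the master condition, and lift $j$. This proves (1).

For (2), let $\theta=\kappa^{+n+1}$, so $|H(\theta)|=\theta$. Applying Lemma \ref{lemma: subcompact} to a model which contains $H(\theta)$, and deriving a measure, we see that $\kappa$ is $\kappa^{+n}$-supercompact. So (1) applies. Let $g$ be generic for $\mathbb{Q}=\Col(\kappa,\theta)$ over $V[G]$ and let $T\in V[G][g]$ be a $\kappa$-tree on $\kappa$. Pick a transitive $M\prec H(\theta^+)$ of size $\theta$ which is closed under $<\kappa$-sequences and contains $H(\theta)$, $\mathbb{P}\ast\dot{\mathbb{Q}}$ and a name for $T$. Let $j\colon M\to N$ be as in Lemma \ref{lemma: subcompact}. By passing to an elementary submodel, we may assume that $|N|=\theta$.

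Since $j\image M\in N$, we have $H(\theta)\subseteq N$, and so $\theta=(\kappa^{+n+1})^N$. Thus, $j(\mathbb{P}\ast\dot{\mathbb{Q}})$ factors as before, and $j\circ g$ is again a master condition. In $V[G][g]$, the model $N[G][g]$ has size $\kappa$ and is closed under $<\kappa$-sequences, and $\mathbb{R}$ is $\kappa$-closed. So we can construct a generic filter and lift $j$ to $M[G][g]$. A node on the $\kappa$-th level of $j(T)$ determines a cofinal branch through $T$. As $\kappa$ is inaccessible in $V[G][g]$, it is weakly compact.
\end{proof}

Combining Lemma \ref{lemma: upper bound} with Theorem \ref{theorem: levels}, we can place indestructibility between the two hierarchies.
\begin{corollary}
Let $n<\omega$, and let us add to each of the statements below the assumption that $\GCH$ holds in $[\kappa,\kappa^{+\omega})$. In each of the two lists, if a statement holds, then the next one holds in a generic extension.
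\begin{enumerate}
\item[(a1)] $\kappa$ is $\kappa^{+n}$-supercompact.
\item[(a2)] $\kappa$ is measurable, and remains so after forcing with $\Col(\kappa,\kappa^{+m})$, for each $1\leq m\leq n$.
\item[(a3)] $\kappa$ is $\kappa^{+n}$-strongly compact.
\end{enumerate}
\smallskip
\begin{enumerate}
\item[(b1)] $\kappa$ is $\kappa^{+n+1}$-$\Pi^1_1$-subcompact.
\item[(b2)] {\rm(a2)} holds, and $\kappa$ is weakly compact after forcing with $\Col(\kappa,\kappa^{+n+1})$.
\item[(b3)] $\mathcal{L}_{\kappa,\kappa}$-compactness for languages of size $\kappa^{+n+1}$ holds.
\end{enumerate}
\end{corollary}

\section{Questions}
Lemma \ref{lemma: barrier} shows that a different idea is needed at the first singular cardinal above $\kappa$.
\begin{question}
Does the existence of an indestructibly measurable cardinal imply the consistency of a cardinal $\kappa$ which is $\kappa^{+\omega}$-strongly compact? Does it imply the consistency of a strongly compact cardinal?
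\end{question}

The measurability of $\kappa$ in the ground model was used in order to form the first ultrapower.
\begin{question}
Assume only that $\kappa$ is weakly compact after forcing with $\Col(\kappa,2^\kappa)$. Does it follow that there is a model with an inaccessible cardinal $\delta$ such that every $\delta$-complete filter on $\delta$ extends to a $\delta$-complete ultrafilter?
\end{question}

\end{document}
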